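\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Sp{{\mathbb S}}
\def\HH{{\mathscr H}}
\def\MM{{\mathscr M}}
\def\RR{{\mathscr R}}
\def\OO{{\mathscr O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the exact reachable space for parabolic equations in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the reachable space of the heat equation in the unit ball of $\R^d$, for every $d\geq1$, with $L^2$ Dirichlet controls on the whole sphere. It is an explicit Hilbert space of holomorphic functions on $\Omega_1=\{z\in\C^d \mid |\Re z|+|\Im z|<1\}$: a weighted Bergman space for $d=2$, a Hardy space for $d=3$, and a weighted Bergman--Sobolev space in general. It does not change when time-dependent holomorphic terms of order $0$ and $1$, of any size, are added to the equation. This replaces the two inclusions of Ervedoza and Tendani-Soler by an equality, under weaker assumptions. We also show that the ball is the only smooth bounded domain in which holomorphy near the closure of the natural complex domain implies reachability. The main tool is an energy identity derived from \'Asgeirsson's mean value theorem.
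\end{abstract}

\noindent\textbf{Keywords:} Control theory, Parabolic equations, Reachable space, Bergman spaces.
\smallskip

\noindent\textbf{MSC 2020:} 35K05, 93B03, 32A36.
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article identifies the states that a heat equation with lower order terms can reach in a ball by means of square integrable boundary controls, and shows in what sense the ball is exceptional.

\subsection{Main results}

Let $d\geq1$, let $\Omega$ be the open unit ball of $\R^d$, and let $\Sp=\partial\Omega$. All functions are complex valued.

\paragraph{Reachable space in the ball.}
We study the system
\begin{equation}\label{Heat}
\left\{\begin{array}{ll}
\partial_ty-\Delta y+qy+W\cdot\nabla y=0,&\text{ in }(0,T)\times\Omega,\\
y=u,&\text{ on }(0,T)\times\Sp,\\
y(0,\cdot)=y_0,&\text{ in }\Omega,
\end{array}\right.
\end{equation}
and its reachable set
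$$
\RR_{lin}(y_0,T):=\{y(T,\cdot)\mid y\text{ solves \eqref{Heat} with }u\in L^2((0,T)\times\Sp)\}.
$$
Points of $\C^d$ are written $z=a+\ii b$ with $a,b\in\R^d$. We put $z\cdot\zeta=\sum z_j\zeta_j$ and $z^2=z\cdot z$, and $\mathrm dV$ is the Lebesgue measure of $\C^d$. On holomorphic functions, $\nabla$ and $\Delta$ are taken with respect to $z$, and $\nabla^jf$ is the tensor of all derivatives of order $j$. As in \cite{ETS}, for $\alpha>0$,
$$
\Omega_\alpha:=\{a+\ii b\mid |a|+\alpha|b|<1\},\qquad \RR_\alpha:=\mathcal C(\overline\Omega_\alpha)\cap\Hol(\Omega_\alpha).
$$
A function in $\Hol(\Omega_1)$ is identified with its restriction to $\Omega$. We set $\gamma:=(d-1)/2$ and, on $\Omega_1$,
$$
\delta:=1-|a|-|b|,\qquad \kappa:=1-(|a|^2-|b|^2)^2,\qquad
P:=\big(1-(|a|+|b|)^2\big)\big(1-(|a|-|b|)^2\big).
$$
The function $\delta$ is comparable to the distance to $\partial\Omega_1$, and $\kappa$ to the distance to the edge $\Sigma:=\Sp\cup\ii\Sp$.

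\begin{definition}\label{Def}
Fix an integer $m\geq0$ with $m>(d-3)/4$. We denote by $\HH$ the Hilbert space of all $f\in\Hol(\Omega_1)$ such that
$$
\|f\|_\HH^2:=\sum_{j=0}^m\int_{\Omega_1}|\nabla^jf|^2\,\delta^{2m}P^{-(d-1)/2}\dd V<\infty .
$$
With $k_d:=\lfloor(d-1)/4\rfloor$, we denote by $\MM$ the algebra of all $\phi\in\Hol(\Omega_1)$ such that
$$
\|\phi\|_\MM:=\sum_{j=0}^{k_d}\|\kappa^j\nabla^j\phi\|_{L^\infty(\Omega_1)}<\infty.
$$
\end{definition}

The space $\HH$ does not depend on $m$ (Proposition \ref{Prop-Spaces}). For $d=1$ it is the Bergman space of the square, and for $d=2$ it is the Bergman space with weight $P^{-1/2}$. For $d=3$ it is the Hardy space defined by
\begin{equation}\label{Hardy-3}
\sup_{0<r<1}\int_0^1\!\!\int_{\Sp\times\Sp}\big|f\big(r\tau p+\ii r(1-\tau)p'\big)\big|^2\,\tau(1-\tau)\dd p\dd p'\dd\tau<\infty,
\end{equation}
see Remark \ref{Rk-3}. For $d\leq4$, $\MM$ consists of all bounded holomorphic functions on $\Omega_1$. In every dimension, $\RR_\alpha$ embeds continuously in both $\MM$ and $\HH$ when $\alpha<1$.

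Our main result reads as follows. In it, $L^\infty(0,T;\MM)$ stands for the measurable functions of $(t,z)$ whose $\MM$ norm is bounded in $t$.

\begin{theorem}\label{Thm-Main}
Let $d\geq1$, $T>0$, $q\in L^\infty(0,T;\MM)$ and $W\in L^\infty(0,T;\MM^d)$. Then, for every $y_0\in H^{-1}(\Omega)$,
$$
\RR_{lin}(y_0,T)=\HH .
$$
Moreover, there is $C>0$ such that, for $y_0=0$ and all $y_1\in\HH$,
$$
C^{-1}\|y_1\|_\HH\leq\inf\big\{\|u\|_{L^2((0,T)\times\Sp)}\ \big|\ y(T)=y_1\big\}\leq C\|y_1\|_\HH .
$$
\end{theorem}

In \cite{ETS}, targets and coefficients are taken in $\RR_\alpha$ with $\alpha<1$. What happens at $\alpha=1$ depends on the dimension.

\begin{corollary}\label{Cor}
\emph{(i)} Under the assumptions of Theorem \ref{Thm-Main}, $\RR_1\subset\RR_{lin}(y_0,T)$ if and only if $d\leq3$. In that case every bounded holomorphic function on $\Omega_1$ is reachable.

\emph{(ii)} If $d\leq4$, the equality $\RR_{lin}(y_0,T)=\HH$ holds for all bounded $q$ and $W$ that are holomorphic in $z\in\Omega_1$. If $d\geq8$, it fails for $W=0$ and some $q\in\mathcal C([0,T];\RR_1)$.
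\end{corollary}

\paragraph{Reachable space in other domains.}
In a bounded smooth domain $\mathcal D\subset\R^d$, the reachable states of the heat equation extend holomorphically to
$$
\mathcal E(\mathcal D):=\{a+\ii b\mid a\in\mathcal D,\ |b|<\dist(a,\partial\mathcal D)\},
$$
and this set cannot be enlarged \cite{SW}. Since $\mathcal E(\Omega)=\Omega_1$, one may hope to describe the reachable space in $\mathcal D$ by a growth condition in $\mathcal E(\mathcal D)$. This is possible only in a ball.

\begin{theorem}\label{Thm-Rigid}
Let $\mathcal D\subset\R^d$ be a bounded connected open set with smooth boundary, and let $T>0$. Consider \eqref{Heat} in $\mathcal D$, with $q=0$, $W=0$, $y_0=0$ and $u\in L^2((0,T)\times\partial\mathcal D)$. All functions holomorphic near $\overline{\mathcal E(\mathcal D)}$ are reachable if and only if $\mathcal D$ is a ball.

More precisely, suppose that $\mathcal D$ is not a ball and has inradius $R$. Then there are $e\in\Sp$, $\varepsilon>0$ and a bounded holomorphic function $g$ on $\{\zeta\in\C\mid|\Im\zeta|<R+\varepsilon\}$ such that $x\mapsto g(e\cdot x)$ is not reachable.
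\end{theorem}

\subsection{Related references and comparison with earlier results}

The closest work is that of Ervedoza and Tendani-Soler. They prove in \cite[Theorem 1.1]{ETS} that, if $q$ and $W$ are bounded in time with values in $\RR_{\alpha_0}$ for some $\alpha_0<1$, then
\begin{equation}\label{Sandwich}
\bigcup_{\alpha\in(0,1)}\RR_\alpha\subset\RR_{lin}(y_0,T)\subset\Hol(\Omega_1).
\end{equation}

\paragraph{In dimension $d=1$.}
For $q=W=0$, inclusions between the reachable space and spaces of holomorphic functions were obtained in \cite{MRR,DE,HKT}. The reachable space was then written as a sum of two Bergman spaces on sectors \cite{Orsoni,KNT}, on the basis of the half-line result \cite{AHS}. Finally Hartmann and Orsoni \cite{HO} identified it with the Bergman space of the square. Glass \cite{Glass} has recently found the sharp exponential rate of the cost of reaching these states in small time. The equality with the Bergman space persists for small holomorphic potentials \cite{ELT}, and two-sided inclusions are known for $q(x)=x^2$ \cite{HO2}.

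\paragraph{In dimension $d\geq2$.}
For $q=0$ and $W=0$, Strohmaier and Waters \cite{SW} showed that functions holomorphic near $\overline\Omega_1$ are reachable in the ball, and they raised the question of general domains. We know of no earlier identification of the reachable space of a bounded domain of dimension $d\geq2$ with an explicit function space, even without lower order terms.
\medskip

The comparison is thus the following.
\begin{itemize}
\item Theorem \ref{Thm-Main} turns \eqref{Sandwich} into an equality, and asks for holomorphy of the coefficients in $\Omega_1$ only.
\item It extends \cite{HO} to all dimensions, with an independent proof. For $d=1$ it removes the smallness assumption of \cite{ELT}, and allows drifts and time-dependent coefficients.
\item Theorem \ref{Thm-Rigid} shows that the reachability theorem of \cite{SW} extends to no other smooth bounded domain.
\end{itemize}
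We do not address the $L^\infty$ controls or the semilinear equations also considered in \cite{ETS}. For $d\geq5$, we do not claim that the number $k_d$ of derivatives required of the coefficients is minimal.

\subsection{Ideas and strategy of the proofs}

If $y$ is holomorphic in $z$ and $\partial_ty=\Delta y$, then $\partial_t|y|^2=\frac12(\Delta_a-\Delta_b)|y|^2$. By \'Asgeirsson's theorem \cite{Asg}, a function annihilated by $\Delta_a-\Delta_b$ has the same mean on $\Sp$ and on $\ii\Sp$. In H\"ormander's formulation (\cite[Section 7.3]{Hor}, \cite{Hor2}), the difference of the two surface measures equals $\frac12(\Delta_a-\Delta_b)\rho$ for a distribution $\rho$ supported in $\overline\Omega_1$. Putting these two facts together gives
\begin{equation}\label{Balance}
\frac{\mathrm d}{\mathrm dt}\langle\rho,|y|^2\rangle=\|y\|_{L^2(\Sp)}^2-\|y\|^2_{L^2(\ii\Sp)} .
\end{equation}
This identity bounds the final state by the control. Wick's rotation $z\mapsto\ii z$, introduced in this context in \cite{SW} and used again in \cite{ETS}, exchanges the two spheres and reverses time. After this rotation, \eqref{Balance} bounds a control by the final state.

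Two difficulties remain. First, $\rho$ is not a measure when $d\geq4$, and we must prove that $\langle\rho,|f|^2\rangle$ is still comparable to $\|f\|_\HH^2$ for holomorphic $f$. This is done in Section \ref{Sec-Identity}, after the preparations of Sections \ref{Sec-Spaces} and \ref{Sec-Hol}. Second, the term $W\cdot\nabla$ loses a derivative. In Section \ref{Sec-Reach} we recover it by conjugating the equation with $e^{Kz^2}$, in the spirit of the gauge transforms used for Schr\"odinger equations \cite{Doi}. Section \ref{Sec-Rigid} proves Theorem \ref{Thm-Rigid} by bounding from below the cost of reaching a plane wave.

\section{Weighted spaces of holomorphic functions on $\Omega_1$}\label{Sec-Spaces}

This section collects the properties of $\HH$ and of two neighbouring spaces. We write $A\lesssim B$ for $A\leq CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. Directly from the definitions, in $\Omega_1$,
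\begin{equation}\label{Geom}
\delta\simeq\dist(\cdot,\partial\Omega_1),\qquad
\kappa\simeq1-\max(|a|,|b|)=\delta+\min(|a|,|b|)\simeq\dist(\cdot,\Sigma),\qquad P\simeq\delta\kappa .
\end{equation}
The functions $\delta$, $\kappa$ and $P$ are invariant under $z\mapsto\ii z$.

For $s\in\{-\frac12,0,\frac12\}$ and an integer $m\geq0$ with $2m-2s-\gamma>-1$, we set
$$
\omega_{s,m}:=\delta^{2m-2s}P^{-\gamma},\qquad\|f\|_s^2:=\sum_{j=0}^m\int_{\Omega_1}|\nabla^jf|^2\omega_{s,m}\dd V .
$$
Thus $\|f\|_0=\|f\|_\HH$, and $k_d$ is the smallest admissible $m$ for $s=-\frac12$. We also write $f_r(z):=f(rz)$ and, for $s\in\{0,\frac12\}$,
$$
[f]_s^2:=\int_\Omega(1-|x|)^{1-2s}\big(|f(x)|^2+|f(\ii x)|^2\big)\dd x .
$$

\begin{proposition}\label{Prop-Spaces}
The following hold for $f\in\Hol(\Omega_1)$.
\begin{enumerate}
\item Different admissible $m$ give equivalent norms $\|\cdot\|_s$, and
\begin{equation}\label{Equiv}
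\|f\|_s^2\simeq\sum_{j=0}^m\int_{\Omega_1}\kappa^{-2(m-j)}|\nabla^jf|^2\omega_{s,m}\dd V
\simeq\int_{\Omega_1}|\nabla^mf|^2\omega_{s,m}\dd V+\sum_{j<m}|\nabla^jf(0)|^2 .
\end{equation}
\item $\|f\|_{-1/2}\lesssim\|f\|_0$, $\ \|\nabla f\|_{-1/2}\lesssim\|f\|_{1/2}$, and $\|\phi f\|_{-1/2}\lesssim\|\phi\|_\MM\|f\|_{-1/2}$ for $\phi\in\MM$.
\item For $r\in[\frac12,1)$, $\|f_r\|_0\lesssim\|f\|_0$ and $\|\phi_r\|_\MM\leq\|\phi\|_\MM$. Also $\|f\|_0\leq\liminf_{r\to1}\|f_r\|_0$.
\item $[f]_0\lesssim\|f\|_0$.
\item For $\alpha<1$, $\RR_\alpha$ embeds continuously in $\MM$ and in $\HH$.
\end{enumerate}
\end{proposition}

The proof relies on weighted inequalities of Hardy--Littlewood type for the quantity $I(f;\beta,c):=\int_{\Omega_1}|f|^2\delta^\beta\kappa^c\dd V$.

\begin{lemma}\label{Lem-Hardy}
Let $f\in\Hol(\Omega_1)$. For all real $\beta$ and $c$, $I(\nabla f;\beta+2,c)\lesssim I(f;\beta,c)$. If $\beta>-1$ and $\beta+c>-d-1$, then $\delta^\beta\kappa^c$ is integrable and
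\begin{equation}\label{Hardy}
I(f;\beta,c)\lesssim I(\nabla f;\beta+2,c)+|f(0)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the ball $B(z,\delta(z)/4)$, the functions $\delta$ and $\kappa$ are comparable to their values at $z$. The first claim follows from Cauchy's estimate in these balls and Fubini's theorem.

Let now $\beta>-1$ and $\beta+c>-d-1$. We claim that, for each fixed $N\geq1$,
\begin{equation}\label{Volume}
\int_{\Omega_1\cap B(\zeta,N\delta(\zeta))}\delta^\beta\kappa^c\dd V\lesssim\delta(\zeta)^{2d+\beta}\kappa(\zeta)^c,\qquad\zeta\in\Omega_1 .
\end{equation}
Since $\Omega_1$ is convex, the integral of $\delta^\beta$ over a ball of radius $t$ on which $\delta\lesssim t$ is $O(t^{2d+\beta})$. Put $t=\delta(\zeta)$. If $\kappa(\zeta)/t$ is large, then $\kappa\simeq\kappa(\zeta)$ on the domain of integration and \eqref{Volume} follows. Otherwise $\kappa(\zeta)\simeq t$. As $\Sigma$ has dimension $d-1$, the part of the domain where $\kappa\simeq2^{-j}t$ is covered by $O(2^{j(d-1)})$ balls of radius $2^{-j}t$. It contributes $O(2^{-j(d+1+\beta+c)}t^{2d+\beta+c})$, which is summable over $j\geq0$. This proves \eqref{Volume}, and $\zeta=0$ gives the integrability.

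Choose $\varepsilon>0$ such that $\beta-\varepsilon$ satisfies the same two conditions as $\beta$. From $\delta(rz)=1-r(|a|+|b|)$ we get $|z-rz|\leq\delta(rz)$ and $\int_0^1\delta(rz)^{-1-\varepsilon}|z|\dd r\lesssim\delta(z)^{-\varepsilon}$. The Cauchy--Schwarz inequality, followed by the mean value inequality in $B(rz,\delta(rz)/4)$, then gives for some fixed $N$
\begin{align*}
|f(z)-f(0)|^2&\lesssim\delta(z)^{-\varepsilon}\int_0^1|\nabla f(rz)|^2\delta(rz)^{1+\varepsilon}|z|\dd r\\
&\lesssim\delta(z)^{-\varepsilon}\int_{\{\zeta\,:\,|z-\zeta|<N\delta(\zeta)\}}|\nabla f(\zeta)|^2\delta(\zeta)^{2+\varepsilon-2d}\dd V(\zeta).
\end{align*}
We integrate against $\delta^\beta\kappa^c$ and apply \eqref{Volume} with $\beta-\varepsilon$. This yields \eqref{Hardy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-Spaces}]
\emph{Item 1.} Let $\beta=2m-2s-\gamma$, so that $\omega_{s,m}\simeq\delta^\beta\kappa^{-\gamma}$, and let $c_j=-\gamma-2(m-j)$. Then $\beta+c_j=2j-2s-d+1>-d-1$. By \eqref{Hardy} and $\delta\lesssim\kappa$,
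$$
I(\nabla^jf;\beta,c_j)\lesssim I(\nabla^{j+1}f;\beta,c_{j+1})+|\nabla^jf(0)|^2,\qquad j<m .
$$
So the second quantity in \eqref{Equiv} is bounded by the third. The third is bounded by the first by the mean value inequality, and the first by the second because $\kappa\leq1$. The two inequalities of Lemma \ref{Lem-Hardy}, with exponents $(\beta,-\gamma)$, show that $m$ and $m+1$ give equivalent norms.

\emph{Item 2.} The first two bounds follow from $\omega_{-1/2,m}\leq\omega_{0,m}$ and $\omega_{-1/2,m}=\omega_{1/2,m+1}$. For the third, take $m=k_d$. For $l\leq m$, Leibniz' rule gives $|\nabla^l(\phi f)|\lesssim\|\phi\|_\MM\sum_{j\leq m}\kappa^{j-m}|\nabla^jf|$, and \eqref{Equiv} applies.

\emph{Item 3.} Take $m\geq\gamma$. Then $\omega_{0,m}$ is comparable to $\delta^{2m-2\gamma}\big(\delta/(\delta+\min(|a|,|b|))\big)^\gamma$, which is nonincreasing along rays from the origin. A change of variables gives the first bound. The second follows from $\kappa(rz)\geq\kappa(z)$, and the last from Fatou's lemma.

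\emph{Item 4.} For $x\in\Omega$, we have $\delta\simeq\kappa\simeq1-|x|$ on $B(x,\delta(x)/4)$, and hence $\kappa^{-2m}\omega_{0,m}\simeq(1-|x|)^{1-d}$ there. Apply the mean value inequality in this ball, multiply by $1-|x|$, integrate in $x$ and use \eqref{Equiv}. The same argument applies on $\ii\Omega$.

\emph{Item 5.} In $\Omega_1$ we have $1-|a|-\alpha|b|\geq(1-\alpha)(1-|a|)\gtrsim\kappa$. Cauchy's estimates thus give $|\nabla^jf|\lesssim\kappa^{-j}\|f\|_{L^\infty(\Omega_\alpha)}$. Finally, $\kappa^{-2m}\omega_{0,m}$ is integrable by Lemma \ref{Lem-Hardy}.
\end{proof}

The next lemma will absorb error terms that live in the region $\delta\simeq\kappa$.

\begin{lemma}\label{Lem-Absorb}
Let $s\in\{0,\frac12\}$, let $m$ be admissible, and let $\varepsilon,\eta\in(0,1)$. There is $C>0$ such that, for all $f\in\Hol(\Omega_1)$,
$$
J_\varepsilon(f):=\int_{\Omega_1\cap\{\delta\geq\varepsilon\kappa\}}\big(|\nabla^mf|^2+\kappa^{-2m}|f|^2\big)\omega_{s,m}\dd V\leq\eta\|f\|_s^2+C[f]_s^2 .
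$$
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the part where $|b|\leq|a|$. For $a\in\Omega$, put $t=1-|a|$ and $g_a(\zeta)=f(a+t\zeta)$, which is holomorphic in $\Omega_1$. On the part considered, $\delta\simeq\kappa\simeq t$ and $|b|<\theta t$ for some $\theta=\theta(\varepsilon)<1$. Its contribution is therefore at most
$$
C_\varepsilon\int_\Omega t^{1-2s}\sup_{\theta\Omega_1}\big(|g_a|^2+|\nabla^mg_a|^2\big)\dd a .
$$
Fix $\theta'\in(\theta,1)$. For each $\eta'>0$ there is $C$ such that, for all $g\in\Hol(\Omega_1)$,
$$
\sup_{\theta\Omega_1}\big(|g|^2+|\nabla^mg|^2\big)\leq\eta'\int_{\theta'\Omega_1}|g|^2\dd V+C\int_{\frac12\Omega}|g(x)|^2\dd x .
$$
Otherwise Montel's theorem would produce a nonzero holomorphic function on $\theta'\Omega_1$ vanishing on an open subset of $\R^d$.

We apply this to $g_a$ and use Fubini's theorem. If $z\in a+t\theta'\Omega_1$, then $\delta(z)\simeq\kappa(z)\simeq t$ and $|\Re z-a|<t$. Hence the first term contributes at most $C'_\varepsilon\eta'\int\kappa^{-2m}|f|^2\omega_{s,m}\dd V$, and the second at most $C[f]_s^2$. By \eqref{Equiv}, it remains to take $\eta'$ small.
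\end{proof}

\section{Holomorphic extension of solutions of the heat equation}\label{Sec-Hol}

In this section, $q$ and $W$ are only assumed to be bounded and measurable on $(0,T)\times\Omega_1$ and holomorphic in $z$.

\subsection{Preliminaries: Well-posedness and null-controllability}

A solution of \eqref{Heat} is a function $y\in L^2((0,T)\times\Omega)$ such that
\begin{equation}\label{Weak}
\int_0^T\!\!\int_\Omega y\,\big(-\partial_t\varphi-\Delta\varphi+q\varphi-\mathrm{div}(W\varphi)\big)=\langle y_0,\varphi(0)\rangle-\int_0^T\!\!\int_\Sp u\,\partial_n\varphi
\end{equation}
for all smooth $\varphi$ on $[0,T]\times\overline\Omega$ that vanish on $\Sp$ and at $t=T$. For $q=0$ and $W=0$, it is classical that each $y_0\in H^{-1}(\Omega)$ and $u\in L^2$ give a unique solution $y^0$, and that $y^0\in\mathcal C([0,T];H^{-1}(\Omega))$; see \cite{LM} and \cite[Section 10.7]{TW}.

Cauchy's estimate gives $|\mathrm{div}\,W|\lesssim(1-|x|)^{-1}$. By Hardy's inequality, $q+W\cdot\nabla$ is then bounded from $L^2(\Omega)$ to $H^{-1}(\Omega)$. Thus $y$ solves \eqref{Heat} exactly when $y-y^0$ is the energy solution with zero data and source $-qy^0-W\cdot\nabla y^0$. In particular the solution exists, is unique, belongs to $\mathcal C([0,T];H^{-1}(\Omega))$, and satisfies
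\begin{equation}\label{Perturb}
\|y-y^0\|_{L^2(0,T;H_0^1(\Omega))}\lesssim\|y^0\|_{L^2((0,T)\times\Omega)} .
\end{equation}

We use the following consequence of parabolic Carleman estimates (\cite{FI,IY}; see also \cite[Sections 1.2 and 4.2]{ETS}). For bounded $q$ and $W$ and any $T>0$, each $y_0\in L^2(\Omega)$ can be driven to $y(T)=0$ by a control with $\|u\|_{L^2}\lesssim\|y_0\|_{L^2}$. The same holds with $H^{-1}(\Omega)$ in place of $L^2(\Omega)$, by taking $u=0$ on an initial time interval. By linearity,
\begin{equation}\label{Null}
\RR_{lin}(y_0,T)=\RR_{lin}(0,T)\qquad\text{for all }y_0\in H^{-1}(\Omega).
\end{equation}

\subsection{Propagation of holomorphy}

The following lemma is a variant of \cite[Theorem 2]{SW} and of \cite[Theorem 2.2 and Lemma 5.1]{ETS}. The proof follows the scheme of \cite{ETS}, with a different contour.

\begin{lemma}\label{Lem-Hol}
Let $y\in L^2((0,T)\times\Omega)\cap\mathcal C([0,T];H^{-1}(\Omega))$ solve the first equation of \eqref{Heat} in the sense of distributions, with $y(0)\in\Hol(\Omega_1)$. Then $y(t)\in\Hol(\Omega_1)$ for all $t\in[0,T]$, $y$ is bounded on compact subsets of $[0,T]\times\Omega_1$, and
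\begin{equation}\label{Integral-Eq}
y(t,z)=y(0,z)+\int_0^t(\Delta y-qy-W\cdot\nabla y)(\tau,z)\dd\tau,\qquad(t,z)\in[0,T]\times\Omega_1 .
\end{equation}
\end{lemma}

\begin{proof}
Inside $\Omega$, the datum $y(0)$ is smooth, and the coefficients are smooth in $x$ uniformly in $t$. Repeated energy estimates for cut-offs of $y$ give $y\in\mathcal C([0,T];\mathcal C^\infty(\Omega))$.

Fix $r\in(0,1)$ and let $U=\{|b|<r(r-|a|)\}$. Let $X$ be the algebra of bounded measurable functions on $\R^d\cup U$ that are holomorphic in $U$, with the supremum norm. Let $G(t,z)=(4\pi t)^{-d/2}e^{-z^2/4t}$ and $\T_t\phi(z)=\int_{\R^d}G(t,z-x)\phi(x)\dd x$. We claim that
\begin{equation}\label{Kernel}
\|\T_t\phi\|_X+\sqrt t\,\|\nabla\T_t\phi\|_X\leq C_r\|\phi\|_X .
\end{equation}
Only points $z=a+\ii b\in U$ need an argument, and after a rotation $b=|b|e_1$. Put $\psi(x)=(|b|-r|x-a|)_+$. On the support of $\psi$ we have $\psi(x)<r(r-|x|)$. Cauchy's theorem in the first variable therefore gives
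$$
\T_t\phi(z)=\int_{\R^d}G\big(t,z-x-\ii\psi(x)e_1\big)\,\phi\big(x+\ii\psi(x)e_1\big)\,\big(1+\ii\partial_1\psi(x)\big)\dd x,
$$
and likewise for the gradient. The vector $\zeta=z-x-\ii\psi(x)e_1$ satisfies $|\Im\zeta|\leq r|x-a|$. Hence $\Re(\zeta^2)\geq(1-r^2)|x-a|^2$ and $|\zeta|\leq2|x-a|$, which proves \eqref{Kernel}.

Take $\chi\in\mathcal C_c^\infty(\Omega)$ equal to $1$ on $r\Omega$, and extend $q$ and $W$ by zero to $\R^d\setminus\Omega$. Then $v=\chi y$ satisfies on $\R^d$
$$
v(t)=\T_t(\chi y(0))+\int_0^t\T_{t-\tau}(g-qv-W\cdot\nabla v)(\tau)\dd\tau,
$$
where $g$ is bounded and vanishes on $r\Omega$. The functions $\chi y(0)$, $\nabla(\chi y(0))$, $g(t)$, $q(t)$ and $W(t)$ are bounded in $X$. By \eqref{Kernel}, this is a Volterra equation for $(v,\nabla v)$ with a kernel of size $O((t-\tau)^{-1/2})$, both in $X$ and in $L^\infty(\R^d)$. Its Picard iterates thus converge in $X$ uniformly in $t$, and their limit equals $v$ on $\R^d$. So $y$ has a bounded extension to $[0,T]\times U$ that is holomorphic in $z$. The sets $U$ exhaust $\Omega_1$ as $r\to1$. Finally, \eqref{Integral-Eq} holds for real $z$, hence in $\Omega_1$.
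\end{proof}

\section{An energy identity for the heat equation in $\Omega_1$}\label{Sec-Identity}

We now construct the energy in \eqref{Balance}. Let $\OO$ be the space of functions holomorphic near $\overline\Omega_1$.

\begin{theorem}\label{Thm-Form}
There is a real distribution $\rho$ supported in $\overline\Omega_1$ such that the forms
$$
Q(f,g):=\langle\rho,f\overline g\rangle,\qquad Q(f):=Q(f,f),\qquad S(f):=2Q(f)+2\Re Q(z\cdot\nabla f,f)
$$
satisfy, for all $f,g\in\OO$,
\begin{gather}
2\Re Q(\Delta f,f)=\|f\|^2_{L^2(\Sp)}-\|f\|^2_{L^2(\ii\Sp)},\label{Q1}\\
|Q(f,g)|\lesssim\|f\|_{-1/2}\|g\|_{1/2},\label{Q2}\\
Q(f)\simeq\|f\|_0^2,\qquad S(f)\simeq\|f\|_{1/2}^2.\label{Q3}
\end{gather}
\end{theorem}

The proof occupies the rest of the section. We use the real operators
$$
\mathcal L=\Delta_a+\Delta_b,\qquad\Box=\Delta_a-\Delta_b,\qquad E=a\cdot\nabla_a+b\cdot\nabla_b .
$$
For holomorphic $f$ and $g$,
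\begin{equation}\label{CR}
\mathcal L^m(f\overline g)=4^m\nabla^mf\cdot\overline{\nabla^mg},\qquad\Box|f|^2=4\Re(\overline f\Delta f),\qquad E|f|^2=2\Re(\overline f\,z\cdot\nabla f).
\end{equation}
In this section we fix $m=d$, which is admissible for the three values of $s$.

\subsection{Analytic continuation of the powers of $P$}

For $\lambda\in\C$, let $\rho_\lambda=P^\lambda/\Gamma(\lambda+1)$ in $\Omega_1$ and $\rho_\lambda=0$ elsewhere. The distribution $\rho$ will be a multiple of the analytic continuation of $\rho_\lambda$ to $\lambda=-\gamma$. On smooth strictly pseudoconvex domains, continuation in the exponent of the weight is known to lead to Sobolev spaces \cite{Englis}. Here we need estimates that are uniform up to the edge $\Sigma$.

Let $h=|a|^2-|b|^2$, so that $\kappa=1-h^2$ and $P=1-2|z|^2+h^2$. With $D=(\nabla_a,\nabla_b)$, we have $DP=-4((1-h)a,(1+h)b)$, and a direct computation gives
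\begin{equation}\label{Algebra}
\begin{gathered}
|DP|^2=8\kappa^2-8(1+h^2)P,\qquad Dh\cdot DP=-4h(\kappa+P),\qquad|Dh|^2=2(1+h^2-P),\\
\mathcal Lh=0,\qquad\mathcal LP=4(1+h^2-P)-8d,\qquad EP=2P-2\kappa,\\
|\nabla_aP|^2-|\nabla_bP|^2=16hP,\qquad\Box P=8(d+1)h .
\end{gathered}
\end{equation}
Since $P\rho_{\lambda-1}=\lambda\rho_\lambda$, we deduce for large $\Re\lambda$ that
\begin{equation}\label{Box-rho}
\Box\rho_\lambda=16(\lambda+\gamma)h\rho_{\lambda-1},\qquad
(2-2d-E)\rho_\lambda=2\kappa\rho_{\lambda-1}+(2-2d-2\lambda)\rho_\lambda .
\end{equation}
We set $F^0_\lambda=\rho_\lambda$ and $F_\lambda^{1/2}=(2-2d-E)\rho_\lambda$.

\begin{lemma}\label{Lem-Param}
Let $s\in\{0,\frac12\}$. There are functions $w_\lambda$ and $\widetilde w_\lambda$ on $\Omega_1$, entire in $\lambda$ and real for real $\lambda$, such that, locally uniformly in $\lambda$,
\begin{align*}
w_\lambda&=\frac{4^s\,(P/\kappa)^{2m-2s}P^\lambda}{8^m\,\Gamma(\lambda+2m-2s+1)}+O\Big(\frac\delta\kappa\,\delta^{2m-2s}P^{\Re\lambda}\Big),\\
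\widetilde w_\lambda&=O\Big(\frac\delta\kappa\,\kappa^{-2m}\delta^{2m-2s}P^{\Re\lambda}\Big).
\end{align*}
The distributions $F_\lambda^s$, first defined for large $\Re\lambda$, extend holomorphically to $\Re\lambda>s-\gamma-1$. In this half-plane $w_\lambda$ and $\widetilde w_\lambda$, extended by zero, are integrable and
\begin{equation}\label{Param}
F_\lambda^s=\mathcal L^mw_\lambda+\widetilde w_\lambda\qquad\text{in }\mathcal D'(\C^d).
\end{equation}
\end{lemma}

\begin{proof}
For integers $j$ and $n$, let $\mathcal F(j,n)$ be the set of finite sums
$$
\sum_{l\geq0}p_l(h,\lambda)\,\kappa^{-n-2l}\rho_{\lambda+j+l},
$$
where the $p_l$ are real polynomials. As $P\lesssim\kappa^2$, such a sum is $O(\kappa^{-n}P^{\Re\lambda+j})$. For a function $\phi(h)$,
$$
\mathcal L(\phi\rho_{\mu+2})=\phi|DP|^2\rho_\mu+(\phi\,\mathcal LP+2\phi'Dh\cdot DP)\rho_{\mu+1}+\phi''|Dh|^2\rho_{\mu+2}.
$$
By \eqref{Algebra}, it follows that for each polynomial $p$,
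$$
\mathcal L\big(p\,\kappa^{-n-2}\rho_{\lambda+j+2}\big)-8p\,\kappa^{-n}\rho_{\lambda+j}\in\mathcal F(j+1,n+2).
$$
In particular $\mathcal L$ maps $\mathcal F(j+2,n+2)$ into $\mathcal F(j,n)$. So if $F\in\mathcal F(j,n)$ has leading coefficient $p_0$, then
$$
F-\mathcal L^m\big(8^{-m}p_0\,\kappa^{-n-2m}\rho_{\lambda+j+2m}\big)\in\mathcal F(j+1,n+2).
$$
By \eqref{Box-rho}, $F^s_\lambda\in\mathcal F(j,n)$ with $j=n=-2s$ and $p_0=4^s$. Applying the last step $2m+1$ times gives \eqref{Param} pointwise in $\Omega_1$, with
\begin{gather*}
w_\lambda-4^s8^{-m}\kappa^{-n-2m}\rho_{\lambda+j+2m}\in\mathcal F(j+2m+1,n+2m+2),\\
\widetilde w_\lambda\in\mathcal F(j+2m+1,n+4m+2).
\end{gather*}
The stated bounds follow from $P\simeq\delta\kappa$.

For large $\Re\lambda$, all these functions vanish to high order on $\partial\Omega_1$, since $\kappa^{-1}\lesssim P^{-1/2}$. Then \eqref{Param} holds in $\mathcal D'(\C^d)$. By Lemma \ref{Lem-Hardy}, $w_\lambda$ and $\widetilde w_\lambda$ are holomorphic in $\lambda$ with values in $L^1$ for $\Re\lambda>s-\gamma-1$. Hence \eqref{Param} provides the continuation.
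\end{proof}

From now on $\rho_\lambda$ denotes the continued distribution, for $\Re\lambda>-\gamma-1$.

\subsection{\'Asgeirsson's identity}

The next identity is classical \cite{Asg,Hor,Hor2}. We prove it for the distribution just defined.

\begin{lemma}\label{Lem-Asg}
There is $c_d>0$ such that $\rho:=c_d\,\rho_{-\gamma}$ satisfies, for all $F$ smooth near $\overline\Omega_1$,
\begin{equation}\label{Asg}
\langle\rho,\Box F\rangle=2\int_\Sp\big(F(p)-F(\ii p)\big)\dd p .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Box-rho}, and by Lemma \ref{Lem-Param} with $s=0$, we have for $\lambda>-\gamma$
$$
\langle\Box\rho_\lambda,F\rangle=16(\lambda+\gamma)\int_{\Omega_1}\big(w_{\lambda-1}\mathcal L^m(hF)+\widetilde w_{\lambda-1}hF\big)\dd V .
$$
As $\lambda\downarrow-\gamma$, $w_{\lambda-1}$ stays bounded and $|\widetilde w_{\lambda-1}|\lesssim\kappa^{2(\lambda+\gamma)-d-1}$. The set $\Omega_1\cap\{\kappa<t\}$ has volume $O(t^{d+1})$. So the functions $(\lambda+\gamma)\widetilde w_{\lambda-1}$ are bounded in $L^1$, and they tend to zero uniformly away from $\Sigma$. Therefore $|\langle\Box\rho_{-\gamma},F\rangle|\lesssim\sup_\Sigma|F|$, which means that $\Box\rho_{-\gamma}$ is a measure on $\Sigma$.

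This measure is invariant under $O(d)\times O(d)$ and odd under the exchange of $a$ and $b$. It is thus a multiple of the difference of the surface measures of $\Sp$ and $\ii\Sp$. Taking $F=|a|^2$, we see that the factor is $2d\langle\rho_{-\gamma},1\rangle/|\Sp|$. It remains to check that it is positive.

In the variables $t_1=(|a|+|b|)^2$ and $t_2=(|a|-|b|)^2$, Selberg's integral in two variables \cite[Theorem 8.1.1]{AAR} gives, for $\lambda>0$,
$$
\langle\rho_\lambda,1\rangle=\frac{C}{\Gamma(\lambda+1)}\int_{[0,1]^2}|t_1-t_2|^{2\gamma}\prod_{i=1}^2t_i^{-1/2}(1-t_i)^\lambda\dd t
=\frac{C'\,\Gamma(\lambda+\gamma+1)}{\Gamma(\lambda+\gamma+\frac32)\Gamma(\lambda+2\gamma+\frac32)},
$$
where $C,C'>0$ depend only on $d$. The last expression is positive at $\lambda=-\gamma$.
\end{proof}

\subsection{Positivity on holomorphic functions}

Positivity of $Q$ and $S$ will come from the heat flow itself.

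\begin{lemma}\label{Lem-Pos}
For all $f\in\OO$, $S(f)\geq\frac12[f]_{1/2}^2$ and $Q(f)\geq\frac12[f]_0^2$.
\end{lemma}

\begin{proof}
By \eqref{CR}, $S(f)=\langle\rho,(2+E)|f|^2\rangle$. Since $(2+E)\Box=\Box E$, identity \eqref{Asg} and the divergence theorem give
\begin{equation}\label{Asg2}
\tfrac12\langle\rho,(2+E)\Box F\rangle=\int_\Omega(\Delta_aF)(x)\dd x-\int_\Omega(\Delta_bF)(\ii x)\dd x .
\end{equation}
Let $R>1$ be such that $f$ is holomorphic near $R\overline\Omega_1$, and let $v(t)=\T_t(\mathbf 1_{R\Omega}f)$. For $t>0$, the function $v(t)$ is entire, and $F=|v|^2$ satisfies
$$
\partial_tF=\tfrac12\Box F,\qquad\Delta_aF=\partial_tF+2|\nabla v|^2,\qquad\Delta_bF=-\partial_tF+2|\nabla v|^2 .
$$
We insert this in \eqref{Asg2} and add the usual energy identity on $\R^d$. This gives
$$
\frac{\mathrm d}{\mathrm dt}\Big(S(v)-\|v\|^2_{L^2(\ii\Omega)}+\|v\|^2_{L^2(\R^d\setminus\Omega)}\Big)
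=-2\|\nabla v\|^2_{L^2(\ii\Omega)}-2\|\nabla v\|^2_{L^2(\R^d\setminus\Omega)}\leq0 .
$$
As $t\to\infty$, $v(t)$ tends to $0$ in $L^2(\R^d)$ and locally uniformly in $\C^d$. The quantity in parentheses is therefore nonnegative. As $t\to0$, $v(t)$ tends to $\mathbf 1_{R\Omega}f$ in $L^2(\R^d)$, and to $f$ locally uniformly in $R\Omega_1$ by Lemma \ref{Lem-Hol} after scaling. Hence
$$
S(f)\geq\|f\|^2_{L^2(\ii\Omega)}-\|f\|^2_{L^2(R\Omega\setminus\Omega)} .
$$
We let $R\to1$. Since $S$ is invariant under $f\mapsto f(\ii\,\cdot)$, the first claim follows.

Next, $\frac{\mathrm d}{\mathrm dr}(r^2Q(f_r))=rS(f_r)$, so that
$$
Q(f)=\int_0^1rS(f_r)\dd r\geq\frac12\int_0^1r^{1-d}\int_{|x|<r}\big(|f(x)|^2+|f(\ii x)|^2\big)\dd x\dd r\geq\frac12[f]_0^2 .
$$
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Form}}

Identity \eqref{Q1} is \eqref{Asg} for $F=|f|^2$.

Write $B_0=Q$ and $B_{1/2}=S$. The transpose of $2+E$ is $2-2d-E$, so $B_s(f)=c_d\langle F^s_{-\gamma},|f|^2\rangle$. By \eqref{CR} and \eqref{Param},
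$$
\langle F^s_{-\gamma},f\overline g\rangle=\int_{\Omega_1}\big(4^mw_{-\gamma}\,\nabla^mf\cdot\overline{\nabla^mg}+\widetilde w_{-\gamma}\,f\overline g\big)\dd V,
$$
where, for some $c,C>0$,
$$
\Big(c-C\frac\delta\kappa\Big)\omega_{s,m}\leq w_{-\gamma}\leq C\omega_{s,m},\qquad|\widetilde w_{-\gamma}|\leq C\frac\delta\kappa\,\kappa^{-2m}\omega_{s,m}.
$$
Recall that $\delta/\kappa$ is bounded. With \eqref{Equiv}, we obtain the upper bounds in \eqref{Q3}. Since $\omega_{0,m}^2=\omega_{-1/2,m}\,\omega_{1/2,m}$, the Cauchy--Schwarz inequality also gives \eqref{Q2}.

For the lower bounds, let $\varepsilon\leq\frac12$ and split the error terms according to whether $\delta<\varepsilon\kappa$ or not. The set $\{\delta\geq\varepsilon\kappa\}$ contains $\frac12\Omega_1$, so $\sum_{j<m}|\nabla^jf(0)|^2\lesssim J_\varepsilon(f)$. By \eqref{Equiv}, with constants independent of $\varepsilon$,
$$
B_s(f)\geq(c'-C'\varepsilon)\|f\|_s^2-C'J_\varepsilon(f).
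$$
We fix $\varepsilon$ small, and then apply Lemma \ref{Lem-Absorb} with $\eta$ small. This gives $\frac{c'}2\|f\|_s^2\leq B_s(f)+C[f]_s^2$. By Lemma \ref{Lem-Pos}, $[f]_s^2\leq2B_s(f)$, and \eqref{Q3} follows. \qed

\begin{remark}\label{Rk-3}
For $d\leq2$, $\rho$ is the integrable function $c_dP^{-\gamma}\mathbf 1_{\Omega_1}$. For $d=3$,
$$
\langle\rho,F\rangle=\frac1{2\pi}\int_0^1\!\!\int_{\Sp\times\Sp}F\big(\tau p+\ii(1-\tau)p'\big)\,\tau(1-\tau)\dd p\dd p'\dd\tau .
$$
Indeed, by Fourier transform, \eqref{Asg} has only one compactly supported solution. By averaging, it suffices to check \eqref{Asg} for this measure when $F$ depends only on $r_1=|a|$ and $r_2=|b|$. Then $r_1r_2\Box F=(\partial_{r_1}-\partial_{r_2})(\partial_{r_1}+\partial_{r_2})(r_1r_2F)$, and the integral of this function along $(\tau,1-\tau)$ is $F(1,0)-F(0,1)$. Together with \eqref{Q3} and item 3 of Proposition \ref{Prop-Spaces}, this proves the description \eqref{Hardy-3}.
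\end{remark}

\section{On the reachable space in the ball}\label{Sec-Reach}

\subsection{The energy estimate with lower order terms}

The two inclusions of Theorem \ref{Thm-Main} come from a single estimate.

\begin{proposition}\label{Prop-Energy}
Let $q$ and $W$ be as in Theorem \ref{Thm-Main}. There is $C>0$ such that every $y$ as in Lemma \ref{Lem-Hol} satisfies
\begin{multline*}
\sup_{t\in[0,T]}\|y(t)\|_\HH^2+\sup_{\frac12\leq r<1}\int_0^T\!\!\int_\Sp|y(t,\ii rp)|^2\dd p\dd t\\
\leq C\Big(\|y(0)\|_\HH^2+\sup_{\frac12\leq r<1}\int_0^T\!\!\int_\Sp|y(t,rp)|^2\dd p\dd t\Big).
\end{multline*}
\end{proposition}

\begin{proof}
Let $r\in[\frac12,1)$, $K>0$ and $v(t,z)=e^{Kz^2}y(t,rz)$. By Lemma \ref{Lem-Hol}, $v$ is Lipschitz in time with values in the bounded holomorphic functions on a neighbourhood of $\overline\Omega_1$. For almost every $t$,
$$
r^2\partial_tv=\Delta v-4Kz\cdot\nabla v-rW_r\cdot\nabla v+\phi v,\qquad
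\phi=4K^2z^2-2dK-r^2q_r+2Kr\,z\cdot W_r .
$$
By \eqref{Q1} and the definition of $S$,
$$
r^2\frac{\mathrm d}{\mathrm dt}Q(v)+\|v\|^2_{L^2(\ii\Sp)}+4KS(v)=\|v\|^2_{L^2(\Sp)}+8KQ(v)-2r\Re Q(W_r\cdot\nabla v,v)+2\Re Q(\phi v,v).
$$
By \eqref{Q2}, \eqref{Q3} and Proposition \ref{Prop-Spaces},
\begin{gather*}
2|Q(W_r\cdot\nabla v,v)|\leq C\|W(t)\|_\MM\|v\|_{1/2}^2\leq C_1S(v),\\
2|Q(\phi v,v)|\leq C_K\|v\|_0\|v\|_{1/2}\leq S(v)+C_K'Q(v).
\end{gather*}
None of the constants depends on $r$ or $t$, and $C_1$ does not depend on $K$. We choose $4K=C_1+1$ and obtain
$$
r^2\frac{\mathrm d}{\mathrm dt}Q(v)+\|v\|^2_{L^2(\ii\Sp)}\leq\|v\|^2_{L^2(\Sp)}+CQ(v).
$$
Multiplication by $e^{\pm Kz^2}$ is bounded on $\HH$. The result now follows from Gronwall's lemma, \eqref{Q3} and item 3 of Proposition \ref{Prop-Spaces}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Main}}

By \eqref{Null}, we may assume that $y_0=0$. We shall use the trace inequality
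\begin{equation}\label{Trace}
\int_\Sp|\varphi(rp)|^2\dd p\lesssim\|\varphi\|_{L^2(\Omega)}\|\nabla\varphi\|_{L^2(\Omega)},\qquad\varphi\in H^1_0(\Omega),\quad\tfrac12\leq r<1,
\end{equation}
obtained by integrating the radial derivative of $|\varphi|^2$ from $r$ to $1$.
\medskip

\noindent{\bf Reachable states belong to $\HH$.}
Let $y^0$ be the solution with control $u$ and without lower order terms. If $u\in\mathcal C_c^\infty((0,T)\times\Sp)$, then $y^0$ is smooth and
$$
\Delta_x\int_0^T|y^0|^2\dd t=|y^0(T)|^2+2\int_0^T|\nabla y^0|^2\dd t\geq0 .
$$
Spherical means of a subharmonic function increase with the radius. Hence
$$
\int_0^T\!\!\int_\Sp|y^0(t,rp)|^2\dd p\dd t\leq\|u\|^2_{L^2},\qquad r<1 .
$$
By density and interior regularity, this holds for all $u\in L^2$. By \eqref{Perturb} and \eqref{Trace}, the solution $y$ of \eqref{Heat} satisfies the same bound for $r\geq\frac12$, up to a constant. Proposition \ref{Prop-Energy} gives $y(T)\in\HH$ and $\|y(T)\|_\HH\lesssim\|u\|_{L^2}$.
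\medskip

\noindent{\bf Elements of $\HH$ are reachable.}
Let $y_1\in\HH$, and set
$$
f(z)=y_1(\ii z),\qquad\widetilde q(t,z)=-q(T-t,\ii z),\qquad\widetilde W(t,z)=\ii W(T-t,\ii z).
$$
This rotation preserves the norms of $\HH$ and $\MM$.

Let $A=-\Delta$ on $\Omega$ with Dirichlet conditions. Hardy's inequality reads $\|(1-|x|)^{-1}\varphi\|_{L^2}\lesssim\|A^{1/2}\varphi\|_{L^2}$, and interpolation gives $\|(1-|x|)^{-1/2}\varphi\|_{L^2}\lesssim\|A^{1/4}\varphi\|_{L^2}$. By duality and item 4 of Proposition \ref{Prop-Spaces},
\begin{equation}\label{Embed}
\|g\|_{H^{-1}(\Omega)}\lesssim\|A^{-1/4}g\|_{L^2(\Omega)}\lesssim\|g\|_\HH,\qquad g\in\HH .
\end{equation}

Let $v$ solve \eqref{Heat} with coefficients $\widetilde q$ and $\widetilde W$, initial datum $f$ and boundary datum $0$. Let $v^0=e^{-tA}f$. The spectral theorem gives
$$
\int_0^\infty\big(t^{-1/2}\|v^0\|^2_{L^2}+t^{1/2}\|\nabla v^0\|^2_{L^2}\big)\dd t\lesssim\|A^{-1/4}f\|^2_{L^2}.
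$$
We apply \eqref{Trace} to $v^0$ and to $v-v^0$, and use \eqref{Perturb} and \eqref{Embed}. This shows that
$$
\sup_{\frac12\leq r<1}\int_0^T\!\!\int_\Sp|v(t,rp)|^2\dd p\dd t\lesssim\|y_1\|_\HH^2 .
$$
Now define $y(t,z):=v(T-t,-\ii z)$. By Lemma \ref{Lem-Hol}, $y$ solves the first equation of \eqref{Heat} in $(0,T)\times\Omega_1$, with coefficients $q$ and $W$, and $y(T)=y_1$. Proposition \ref{Prop-Energy}, applied to $v$, gives
\begin{equation}\label{Bound-y}
\|y(0)\|_\HH^2+\sup_{\frac12\leq r<1}\int_0^T\!\!\int_\Sp|y(t,rp)|^2\dd p\dd t\lesssim\|y_1\|_\HH^2 .
\end{equation}
In particular $y\in L^2((0,T)\times\Omega)$. Along a sequence $r\to1$, the traces on $\Sp$ of $y_r=y(\cdot,r\,\cdot)$ converge weakly to some $u$ with $\|u\|_{L^2}\lesssim\|y_1\|_\HH$.

For $\varphi$ as in \eqref{Weak}, Green's formula gives
$$
\int_0^T\!\!\int_\Omega y_r\Big(-\partial_t\varphi-\frac{\Delta\varphi}{r^2}+q_r\varphi-\frac{\mathrm{div}(W_r\varphi)}r\Big)=\int_\Omega y_r(0)\varphi(0)-\frac1{r^2}\int_0^T\!\!\int_\Sp y_r\,\partial_n\varphi .
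$$
As $r\to1$, $y_r\to y$ in $L^2((0,T)\times\Omega)$, and $y_r(0)\to y(0)$ weakly in $H^{-1}(\Omega)$ by \eqref{Embed}. The factor in parentheses converges almost everywhere. It stays bounded, because $|\mathrm{div}\,W_r|\lesssim(1-|x|)^{-1}$ and $|\varphi|\lesssim1-|x|$. So $y$ satisfies \eqref{Weak} with data $y(0)$ and $u$. Since $y$ is continuous on $[0,T]\times\Omega$, the final state of this solution is $y_1$.

Finally, we subtract from $u$ a control that drives $y(0)$ to $0$. By \eqref{Embed} and \eqref{Bound-y}, it can be chosen with norm $O(\|y_1\|_\HH)$. The difference drives $0$ to $y_1$. \qed

\subsection{Proof of Corollary \ref{Cor}}

If $d\leq3$, $\rho$ is a finite measure by Remark \ref{Rk-3}. Then $\|f_r\|_\HH^2\simeq Q(f_r)\lesssim\|f\|^2_{L^\infty(\Omega_1)}$, so bounded holomorphic functions belong to $\HH$. The first assertion of (ii) is Theorem \ref{Thm-Main} with $k_d=0$. The two negative assertions rest on the following construction.

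Let $d\geq4$ and let $n$ be a large integer. Let $\Lambda\subset\Sp$ be a maximal $n^{-1/2}$-separated set, so that $\#\Lambda\simeq n^\gamma$. For $p,p'\in\Lambda$ and $\zeta=p-\ii p'$, put
$$
e_\zeta(t,z)=\exp\big(n(\zeta\cdot z-1)+n^2\zeta^2(t-T)\big),\qquad\chi(z)=\big(1-(z^2)^2\big)^{d+1}.
$$
Each $e_\zeta$ solves the heat equation. Since $\zeta^2$ is purely imaginary,
$$
|e_\zeta|=e^{-n\delta}e^{-n(|a|-p\cdot a)}e^{-n(|b|-p'\cdot b)}.
$$
We have $|a|-p\cdot a=\frac12|a|\,\big|p-a/|a|\big|^2$, so counting points of $\Lambda$ gives $\sum_pe^{-n(|a|-p\cdot a)}\lesssim(|a|+1/n)^{-\gamma}$. Also $\kappa\lesssim(1+n\delta)(\min(|a|,|b|)+1/n)$ by \eqref{Geom}. Hence $\kappa^{d-1}\sum_\zeta|e_\zeta|\lesssim1$. As $1-(z^2)^2$ vanishes on $\Sigma$, the derivatives of $\chi$ of order at most $2$ are $O(\kappa^{d-1})$. So, for any choice of signs, $\phi_n=\sum_\zeta\pm\chi e_\zeta$ satisfies
\begin{equation}\label{phi-up}
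|\phi_n|\lesssim1,\qquad|(\partial_t-\Delta)\phi_n|\lesssim n\qquad\text{on }[0,T]\times\Omega_1 .
\end{equation}

Consider the set where $\frac14\leq|a|\leq\frac34$, $\frac1n\leq\delta\leq\frac2n$, and $a/|a|$ and $b/|b|$ are within $n^{-1/2}$ of $p$ and $p'$. Its volume is comparable to $n^{-d}$. On it, $|e_\zeta|\simeq1$ and $|\chi|\geq\kappa^{d+1}\gtrsim1$, so $|\nabla^m(\chi e_\zeta)|\gtrsim n^m$. Thus $\|\chi e_\zeta(T)\|^2_\HH\gtrsim n^{\gamma-d}$. Averaging over the signs, we find a choice for which
\begin{equation}\label{phi-low}
\|\phi_n(T)\|_\HH^2\gtrsim n^{2\gamma}n^{\gamma-d}=n^{(d-3)/2}.
\end{equation}
By \eqref{phi-up}, \eqref{phi-low} and the closed graph theorem, $\RR_1\not\subset\HH$. This completes (i).

Let $d\geq8$. Consider the Banach space of all $\phi$ such that $\phi$ and $(\partial_t-\Delta)\phi$ belong to $\mathcal C([0,T];\RR_1)$. Since $(d-3)/4>1$, the same argument gives an element with $\phi(T)\notin\HH$, and we may assume that $|\phi|\leq\frac12$. Let $y=1+\phi$ and $q=-(\partial_t-\Delta)\phi/y\in\mathcal C([0,T];\RR_1)$. The limit $r\to1$ used above shows that $y$ solves \eqref{Heat} with $W=0$ and $u=y|_\Sp$. By \eqref{Null}, $y(T)$ is reachable from any $y_0$, but it is not in $\HH$. \qed

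\section{On the reachable space in other domains}\label{Sec-Rigid}

This section proves Theorem \ref{Thm-Rigid}. The case of a ball is \cite[Theorem 1]{SW}, and also follows from Theorem \ref{Thm-Main}. Assume then that $\mathcal D$ is not a ball, so that $d\geq2$.

After a translation and a dilation, $\Omega$ is a largest ball contained in $\mathcal D$. Then $\overline{\mathcal E(\mathcal D)}\subset\{|\Im z|\leq1\}$. Since $\mathcal D$ is connected and differs from $\Omega$, it meets $\Sp$. After a rotation, $e_1\in\mathcal D$. We shall prove that the plane waves $f_k(z)=e^{-\ii kz_1}$ cost exponentially more than $e^k$, which is their supremum on $\mathcal E(\mathcal D)$.

\begin{proposition}\label{Prop-Cost}
There are $\varepsilon,c>0$ and a sequence $k\to\infty$ such that any control driving $0$ to $f_k$ in $\mathcal D$ satisfies $\|u\|_{L^2}\geq ce^{(1+2\varepsilon)k}$.
\end{proposition}

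Theorem \ref{Thm-Rigid} follows from this. Indeed, the reachable space, normed by the minimal cost, is a Hilbert space continuously embedded in $H^{-1}(\mathcal D)$. If it contained $g(x_1)$ for every bounded holomorphic $g$ on $\{|\Im\zeta|<1+\varepsilon\}$, the closed graph theorem would bound the cost of $f_k$ by $Ce^{(1+\varepsilon)k}$.

To prove the proposition, we build linear forms that are large on $f_k$ and small on all heat kernels centred near $\partial\mathcal D$. We write $K_\eta=\{p\in\R^d\mid\dist(p,\partial\mathcal D)\leq\eta\}$.

\subsection{Construction of the linear forms}

\begin{lemma}\label{Lem-Mu}
There are $\sigma_0,\eta>0$ and a complex measure $\mu$ with compact support in $\{\xi\in\R^d\mid\xi_1\leq-1\}$ such that $F(\zeta)=\int e^{\zeta\cdot\xi}\dd\mu(\xi)$ satisfies $F(e_1)=1$ and
$$
|F(\sigma(e_1+\ii p))|\leq\tfrac12
$$
whenever $\sigma\geq0$, $p\in K_\eta$, and either $\sigma\leq\sigma_0$ or $|p|^2\leq1+\eta$.
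\end{lemma}

\begin{proof}
The spiral $\{e^{-\sigma(1-\ii)}\mid\sigma\geq0\}\cup\{0\}$ is a Jordan arc that does not contain $1/e$. By Runge's theorem, there is a polynomial $\Pi$ with $\Pi(0)=0$, $\Pi(1/e)=1$ and $|\Pi|\leq\frac14$ on the spiral. For $N>0$, let
$$
F(\zeta)=\Pi(e^{-\zeta_1})\prod_{j=2}^d\frac{\sinh(N\zeta_j)}{N\zeta_j}.
$$
This function has the required form, and $F(e_1)=1$. At $\zeta=\sigma(e_1+\ii p)$, the factor of index $j$ is bounded by $\min(1,|N\sigma p_j|^{-1})$.

By continuity, there are $\sigma_0,\sigma_1,\eta_0>0$ such that, for $p\in K_1$, we have $|\Pi(e^{-\sigma(1+\ii p_1)})|\leq\frac12$ as soon as $\sigma\leq\sigma_0$, or $\sigma\geq\sigma_1$, or $|p_1+1|\leq\eta_0$. As $\eta\to0$, the compact sets
$$
\{p\in K_\eta\mid|p|^2\leq1+\eta,\ |p_1+1|\geq\eta_0\}
$$
decrease to a subset of $\Sp\setminus\{\pm e_1\}$, because $e_1\notin\partial\mathcal D$. For small $\eta$, $\max_{j\geq2}|p_j|$ is therefore bounded below on this set. It remains to take $N$ large.
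\end{proof}

Let $M\geq1$ bound the total variation of $\mu$, and let $L\geq1$ bound $|\xi|$ on its support. Let $0<\nu\leq\min(\frac14,L^{-2},\eta)$. For $n\geq1$, we set $k=n/\nu$ and
$$
\ell_n(f):=\int f\big(\ii(e_1+\xi/k)\big)\dd\mu^{*n}(\xi),
$$
where $\mu^{*n}$ is the $n$-th convolution power. On the support of $\mu^{*n}$,
\begin{equation}\label{Support}
|e_1+\xi/k|^2\leq1-2\nu+L^2\nu^2\leq1-\nu<(1-\nu^2)^2 .
\end{equation}
Moreover, $\ell_n(f_k)=e^kF(e_1)^n=e^k$.

\begin{lemma}\label{Lem-Gauss}
Let $g_{\tau,p}(z)=e^{-\tau(z-p)^2}$. If $\nu$ is small enough, then
$$
|\ell_n(g_{\tau,p})|\leq2^d(3/4)^ne^{-\nu^2\tau}\qquad\text{for all }n\geq1,\ \tau>0,\ p\in K_{\nu^2}.
$$
\end{lemma}

\begin{proof}
Put $\sigma=2\tau/k$, so that $\nu\tau=\sigma n/2$. We have $|p|^2\geq1-2\nu^2\geq1-\nu/2$, and $g_{\tau,p}(\ii x)=e^{\tau(x+\ii p)^2}$. By \eqref{Support},
\begin{equation}\label{Trivial}
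|\ell_n(g_{\tau,p})|\leq M^ne^{-\tau(|p|^2-1+\nu)}.
\end{equation}

\emph{The case $\sigma\geq\sigma_*:=8\log(2M)$.} The right side of \eqref{Trivial} is at most $M^ne^{-\sigma n/8}e^{-\nu\tau/4}\leq2^{-n}e^{-\nu^2\tau}$.

\emph{The case $\sigma\geq\sigma_0$ and $|p|^2\geq1+\eta$.} The right side of \eqref{Trivial} is at most $M^ne^{-\sigma_0\eta n/(2\nu)}e^{-\nu\tau}$, which suffices for small $\nu$.

\emph{The remaining case.} Here $\sigma\leq\sigma_*$, and $\zeta=\sigma(e_1+\ii p)$ satisfies $|F(\zeta)|\leq\frac12$ by Lemma \ref{Lem-Mu}. Since $|e^{\zeta\cdot\xi}|\leq1$ on the support of $\mu$, we have for $\theta\in\R^d$
$$
|F(\zeta+\theta)|\leq\tfrac12+M(e^{L|\theta|}-1)\leq\tfrac12e^{2ML|\theta|}.
$$
Let $Z$ be a standard Gaussian vector in $\R^d$. Then $e^{\tau|\xi|^2/k^2}=\mathbb E\,e^{\sqrt{\sigma\nu/n}\,Z\cdot\xi}$, and so
$$
\ell_n(g_{\tau,p})=e^{\tau(e_1+\ii p)^2}\,\mathbb E\Big[F\big(\zeta+\sqrt{\sigma\nu/n}\,Z\big)^n\Big].
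$$
The first factor has modulus at most $e^{2\nu^2\tau}=e^{-\nu^2\tau}e^{3\sigma\nu n/2}$. Using $\mathbb E\,e^{c|Z|}\leq2^de^{dc^2/2}$, we get
$$
|\ell_n(g_{\tau,p})|\leq2^d\,2^{-n}\exp\Big(\big(\tfrac32+2dM^2L^2\big)\sigma_*\nu n\Big)e^{-\nu^2\tau}.
$$
As $M$, $L$ and $\sigma_*$ do not depend on $\nu$, the claim holds for small $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-Cost}}

Fix $\nu$ as in Lemma \ref{Lem-Gauss}, and $\chi\in\mathcal C_c^\infty(\mathcal D)$ equal to $1$ on $\mathcal D\setminus K_{\nu^2}$. Let $u$ drive $0$ to $f_k$, where $k=n/\nu$, and let $y$ be the corresponding solution. The function
$$
H=(\partial_t-\Delta)(\chi y)=-2\nabla\chi\cdot\nabla y-y\Delta\chi
$$
is supported in $[0,T]\times K_{\nu^2}$, and interior estimates give $\|H\|_{L^1}\lesssim\|u\|_{L^2}$. By Duhamel's formula, for real $z$ with $|z|<1-\nu^2$,
$$
f_k(z)=\int_0^T\!\!\int_{K_{\nu^2}}(4\pi t)^{-d/2}g_{1/(4t),p}(z)\,H(T-t,p)\dd p\dd t .
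$$
On compact subsets of $(1-\nu^2)\Omega_1$, $\Re((z-p)^2)$ has a positive lower bound, uniformly in $p\in K_{\nu^2}$. Both sides are thus holomorphic in $(1-\nu^2)\Omega_1$, and they agree there. By \eqref{Support} we may apply $\ell_n$. Lemma \ref{Lem-Gauss} then gives
$$
e^k=\ell_n(f_k)\lesssim(3/4)^n\|u\|_{L^2},
$$
with a constant independent of $n$. This is the claim, with $2\varepsilon=\nu\log(4/3)$. \qed

\end{document}
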